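\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\N}{\mathbf N}

\begin{document}
\title[Spectral gap for random actions on trees]{Most actions on trees with a perfect local group have a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be the infinitely iterated wreath product of a perfect transitive permutation group. We prove that two Haar-random elements of $W$ almost surely generate a subgroup with open closure, and act on this closure with a spectral gap. In particular, random $4$-regular Cayley graphs of the iterated wreath products of $\Alt(d)$, $d\ge5$, are expanders. Generic non-discrete subgroups of the corresponding Burger--Mozes groups have local spectral gap. We also prove the conjecture of Ab\'ert and Vir\'ag that two random $p$-adic automorphisms generate a subgroup whose closure has full Hausdorff dimension.
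\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be the rooted $d$-ary tree, $d\ge2$, and let $H\le\Sym(d)$ be transitive. The automorphisms of $T$ whose local permutations all lie in $H$ form a profinite group $W=W(H)$. Its quotient $W_k$, acting on the first $k$ levels, is the $k$-fold wreath product $H\wr\dots\wr H$. The power $W^n$ acts on $n$ disjoint copies of $T$.

\begin{defn}
A tree automorphism $u$ is \emph{almost free} if $u^j$ fixes only finitely many vertices for each $j\ne0$. A subgroup $\Gamma$ of a compact group $K$ is \emph{expanding in $K$} if its closure $\overline\Gamma$ is open and the translation action on $\overline\Gamma$ has a spectral gap. The latter means that for some finite $S\subset\Gamma$ and some $\eps>0$,
$$\max_{\gamma\in S}\|\gamma f-f\|\ge\eps\|f\|\qquad\text{for all $f\in L^2(\overline\Gamma)$ of mean zero.}$$
\end{defn}

Ab\'ert and Vir\'ag \cite{AV} for rooted trees, and Ab\'ert and Glasner \cite{AG1} for regular trees, showed that every nontrivial element of a random subgroup is almost free. We show that when $H$ is perfect, one random conjugation turns almost freeness into expansion.

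\begin{thm}[Main theorem]
Assume that $H$ is perfect, and let $u,u'\in W^n$ be almost free. Then for Haar-almost every $c\in W^n$ the group $\langle u,\,c^{-1}u'c\rangle$ is expanding in $W^n$.
\end{thm}

\begin{cor}[Random generators]
Assume that $H$ is perfect and $r\ge2$. Almost surely, $r$ independent Haar-random elements of $W$ generate an expanding subgroup. Hence they generate subgroups of bounded index in the groups $W_k$, and the Cayley graphs of these subgroups form a family of expanders.

If $H=\Alt(d)$ with $d\ge5$, then for each $\delta>0$ there is $\eps>0$ such that, for every $k$, a proportion at least $1-\delta$ of the generating pairs of $W_k$ give a Cayley graph with spectral gap at least $\eps$.
\end{cor}

Neither hypothesis can be weakened. The group $W$ is not virtually abelian, so one element is never enough. If $H$ is not perfect, then $W$ maps onto $(H/H')^{\N}$, and no finitely generated subgroup has open closure. There are also dense finitely generated subgroups without a gap; see the discussion of Segal's group in \cite{Je}.

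Whether random elements of a compact group have a spectral gap is a question that goes back to Gamburd, Jakobson and Sarnak \cite{GJS}. For $\mathrm{SU}(2)$ the gap is known for dense subgroups with algebraic entries \cite{BG2}, and there is a zero--one law (see \cite{PS}), but as far as we know the almost sure statement is open. Among finite groups, boundedly many random elements give expanders in simple groups of Lie type of bounded rank \cite{BG1,BGGT}, and more generally when all nontrivial irreducible representations have dimension at least a fixed power of the order \cite{Sa}. The groups $W_k$ are far from this class, since they all map onto $H$. Rozenman, Shalev and Wigderson \cite{RSW} constructed special expanding generating sets of bounded size in $W_k$, for $H=\Alt(d)$ with $d$ sufficiently large. For random generators the Alon--Roichman theorem \cite{AR} uses on the order of $\log|W_k|\asymp d^k$ elements, and we know of no earlier result with a bounded number.

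The main theorem also applies to unrooted trees. For $F\le\Sym(d+1)$ let $U(F)$ be the Burger--Mozes group \cite{BM} of automorphisms of the $(d+1)$-regular tree with local action $F$.

\begin{cor}[Regular trees]
Let $F$ be $2$-transitive with perfect point stabilizers, for example $F=\Alt(d+1)$ with $d\ge5$, and let $r\ge2$. For Haar-almost every $r$-tuple in $U(F)$, the group $\Gamma$ that it generates satisfies one of the following:
\begin{enumerate}
\item $\Gamma$ is discrete;
\item $\overline\Gamma$ is compact and open, and $\Gamma$ acts on it with a spectral gap;
\item $\overline\Gamma$ has index at most $2$, and $\Gamma$ acts on it with local spectral gap in the sense of \cite{BIS}.
\end{enumerate}
More precisely, in the last two cases $\Gamma\cap K$ is expanding in $K$, where $K$ is the pointwise stabilizer of an edge.
\end{cor}

This is a spectral version of the trichotomy that Ab\'ert and Glasner \cite{AG2} proved for the full automorphism group.

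Part of our argument does not need $H$ to be perfect. For $H$ cyclic of prime order $p$, Ab\'ert and Vir\'ag proved that three random elements generate a subgroup whose closure has full Hausdorff dimension, and conjectured the same for two \cite[Theorem 7.2 and Conjecture 7.3]{AV}. Particular pairs with this property are constructed in \cite{FGU}. We prove the conjecture.

\begin{thm}[Dimension theorem]
Let $H=C_p\le\Sym(p)$. Almost surely, the closed subgroup generated by two independent Haar-random elements of $W$ has Hausdorff dimension $1$. That is, its image $\Gamma_k$ in $W_k$ satisfies $\log|\Gamma_k|/\log|W_k|\to1$.
\end{thm}

\subsection*{Remark}
The sections of the generators at level $m$ are independent random elements of $W$, attached to the edges of a graph with $d^m$ vertices. We prove a spectral bound for these labelled graphs by an induction that moves towards the root. A bound at level $m+1$ implies that only a tiny fraction of the eigenvalues at level $m$ can exceed it. The independence of the labels then removes these eigenvalues, at a cost of $O(m^{-2})$ in the bound. The costs are summable, so the gap survives. To return to the original two generators, we find words whose sections at two given vertices are independent.

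Induction through self-similarity is also the basis of \cite{RSW}, where it is combined with the zig-zag product. For representations of small dimension we adapt the trace argument of Mohanty, O'Donnell and Paredes \cite{MOP} for random $2$-lifts; see \cite{JMOPT} for abelian lifts. Obtaining Haar measure from a variable that occurs only once along a trace is the device of \cite{AV,AG1}.

\subsection*{Organization of the paper}
Section 2 collects facts on expansion, characters and fixed vertices. The main theorem is proved in Section 3, and the other three statements in Section 4. Results carry the number of the subsection that contains them.

\section{Notation and preliminaries}

\subsection{Sections}\label{s:sections}
Groups act on trees from the right. Let $X_m$ be level $m$ of the forest on which $W^n$ acts, so $|X_m|=nd^m$. The \emph{section} $g|_x\in W$ of $g$ at a vertex $x$ is defined by $(xy)g=(xg)(y\,g|_x)$ for $y\in T$. Sections satisfy $(gg')|_x=g|_x\,g'|_{xg}$, and they identify the pointwise stabilizer of $X_m$ with $W^{X_m}$.

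If $g$ is Haar-random then, given its action on $X_m$, the sections $g|_x$, $x\in X_m$, are independent and Haar-random. A Haar-random element of $W$ is almost free with probability one \cite[Theorem 4]{AV}.

\subsection{Almost invariant vectors}\label{s:expanding}
Representations are unitary. We write $D_\pi$ and $\chi_\pi$ for the dimension and the character of $\pi$. Let $\Gamma$ be a group with a homomorphism to a profinite group $K$. We denote the closure of the image by $\overline\Gamma$, and call $\Gamma$ expanding in $K$ if its image is. For a finite set $S\subset\Gamma$, a unit vector $f$ is \emph{$(S,\eps)$-invariant} if $\|\gamma f-f\|\le\eps$ for all $\gamma\in S$.

\begin{lem}
The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is expanding in $K$.
\item For some finite $S$ and $\eps>0$, only finitely many irreducible representations of $K$ contain an $(S,\eps)$-invariant vector.
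\item $\overline\Gamma$ is open, and for some finite $S$ and some $C$, every vector $f$ in every representation $V$ of $K$ satisfies $\dist(f,V^\Gamma)\le C\max_{\gamma\in S}\|\gamma f-f\|$.
\end{enumerate}
They hold whenever some subgroup of $\Gamma$ maps into an open subgroup $K'\le K$ and is expanding in $K'$.
\end{lem}

\begin{proof}
Up to constants, $\max_S\|\gamma f-f\|^2$ is the quadratic form of $\Delta=\sum_{\gamma\in S}(1-\gamma)^*(1-\gamma)$, which respects direct sums. Thus (1) and (3) are equivalent by the Peter--Weyl theorem for $\overline\Gamma$. Under (3), for small $\eps$, an irreducible representation with an $(S,\eps)$-invariant vector occurs in the finite-dimensional space $\ell^2(K/\overline\Gamma)$. This gives (2).

Under (2), $\Delta\ge\eps^2$ in all but finitely many irreducible representations. Enlarge $S$ so that in these exceptions every $S$-fixed vector is $\Gamma$-fixed. The nonzero spectrum of $\Delta$ is then bounded away from zero in all representations of $K$. Also $L^2(K)^\Gamma$ is finite-dimensional, so $\overline\Gamma$ is open. This gives (3).

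The last assertion follows from (2), because an irreducible representation of $K'$ occurs in only finitely many irreducible representations of $K$.
\end{proof}

\subsection{Tensor products}\label{s:tensor}
The next lemma is of a kind familiar from the theory of quantum expanders; compare \cite{Pi}.

\begin{lem}
Let $\Gamma$ be expanding in $K$. There are $S$, $\eps$ and $C$ with the following property. If $U$ is an irreducible representation of $K$, $V$ is a finite-dimensional representation of $\Gamma$, and $U\otimes V$ has an $(S,\eps)$-invariant vector, then $D_U\le CD_V$.
\end{lem}

\begin{proof}
View the vector as an operator $M\colon\overline V\to U$ with $\|M\|_{\HS}=1$, and put $P=(MM^*)^{1/2}$. By the Powers--St\o rmer inequality $\|P-P'\|_{\HS}^2\le\|P^2-P'^2\|_1$ for positive operators, $P$ is $(S,\sqrt{2\eps})$-invariant under conjugation. Let $P_0$ be its average over $\overline\Gamma$. By Lemma \ref{s:expanding}(3), a suitable choice of $S$ and $\eps$ ensures $\|P_0\|^2_{\HS}\ge1/2$.

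Put $J=[K:\overline\Gamma]$. A nonzero $\overline\Gamma$-invariant subspace of $U$ has dimension at least $D_U/J$, because its translates span $U$. Applied to the top eigenspace of $P_0$, this gives $\|P_0\|\le(J/D_U)^{1/2}$. Since $P$ has rank at most $D_V$,
$$\tfrac12\le\tr(PP_0)\le\|P\|_1\|P_0\|\le(JD_V/D_U)^{1/2}.$$
\end{proof}

\subsection{Representations of $W$}\label{s:reps}
Every irreducible representation of $W$ factors through some $W_k$. Those of $W_{k+1}=W_k^d\rtimes H$ are obtained as follows \cite[Chapter 4]{JK}. Take irreducible representations $\rho_1,\dots,\rho_d$ of $W_k$. Let $I\le H$ be the stabilizer of this tuple, and take an irreducible representation $\sigma$ of $I$. Extend $\rho_1\otimes\dots\otimes\rho_d$ to $W_k^d\rtimes I$ by permuting the factors, tensor with $\sigma$, and induce. The result $\pi$ has dimension
\begin{equation}\label{e:dim}
D_\pi=[H:I]\,D_\sigma\prod_iD_{\rho_i}\le|H|\max_iD_{\rho_i}^d .
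\end{equation}
Let $\theta$ be the normalized character of the inducing representation, extended by zero. Then $\chi_\pi/D_\pi$ is the average of the conjugates of $\theta$. Let $h\in H$ be the image of $g\in W_{k+1}$. For $h\in I$, the character of the extended tensor product at $g$ is a product over the cycles of $h$, and a cycle through $i$ contributes one value of $\chi_{\rho_i}$. After normalization, a cycle of length $j\ge2$ contributes at most $D_{\rho_i}^{1-j}\le D_{\rho_i}^{-j/2}$ in absolute value. Hence for $h\in I$,
\begin{equation}\label{e:theta}
|\theta(g)|\le\frac{|\chi_\sigma(h)|}{D_\sigma}\prod_{i:\,ih=i}\frac{|\chi_{\rho_i}(g|_i)|}{D_{\rho_i}}\prod_{i:\,ih\ne i}D_{\rho_i}^{-1/2}.
\end{equation}

Perfectness of $H$ is used only through the next lemma. It is a form of the polynomial representation growth proved by Bartholdi and de la Harpe \cite{BH}.

\begin{lem}
If $H$ is perfect and $s=d+2+\log_2|H|$, then $\sum_{\pi\ne1}D_\pi^{-s}\le1/2$, where $\pi$ runs over the nontrivial irreducible representations of $W$.
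\end{lem}

\begin{proof}
Let $Z_k$ be the same sum for $W_k$, so $Z_0=0$. Suppose $Z_k\le1/2$. The representations of $W_{k+1}$ with $[H:I]D_\sigma\ge2$ contribute at most $|H|2^{-s}(1+Z_k)^d\le1/4$. For the others $I=H$, so the $\rho_i$ are all equal, and $\sigma$ is one-dimensional, hence trivial. They contribute at most $Z_k^d\le1/4$.
\end{proof}

\subsection{From pairs to products}\label{s:products}

\begin{lem}
Let $H$ be perfect and let $\Gamma\to W^N$ be a homomorphism.
\begin{enumerate}
\item If $\Gamma$ is expanding in $W^N$, so is every subgroup of finite index.
\item If $N\ge2$ and $\Gamma$ is expanding in the product of any two of the factors, then it is expanding in $W^N$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{s:reps}, $W^N$ has finitely many irreducible representations of each dimension. So in both cases it suffices to bound the dimension of an irreducible $\pi$ with a sufficiently invariant vector.

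(1) Let $\Gamma'$ have finite index. A vector in $\pi$ that is almost invariant under a suitable finite subset of $\Gamma'$ gives an $(S,\eps)$-invariant vector in the representation induced from $\Gamma'$ to $\Gamma$. This representation is $\pi\otimes\ell^2(\Gamma/\Gamma')$. Lemma \ref{s:tensor} gives $D_\pi\le C[\Gamma:\Gamma']$.

(2) Let $N\ge3$, and assume inductively that $\Gamma$ is expanding in the product of any $N-1$ factors. Write $\pi=\rho_1\otimes\dots\otimes\rho_N$, where without loss of generality $D_{\rho_1}\ge\dots\ge D_{\rho_N}$. Lemma \ref{s:tensor} with $V=\rho_N$ gives $D_{\rho_1}\cdots D_{\rho_{N-1}}\le CD_{\rho_N}$. Since $N\ge3$, this forces $D_{\rho_1}\le C$.
\end{proof}

\subsection{Positive definite majorants}\label{s:majorant}
Spectral bounds control averages of characters, whereas we shall need averages of their absolute values. The following lemma passes from one to the other with no loss in the rate of decay.

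\begin{lem}
There is $\kappa=\kappa(H)\in(0,1/2]$ such that every irreducible representation $\pi$ of every $W_k$ admits a real function $\psi_\pi\ge|\chi_\pi|/D_\pi$ that is a convex combination of normalized irreducible characters of $W_k$, in which the trivial character has weight $D_\pi^{-\kappa}$.
\end{lem}

\begin{proof}
Let $\sigma$ be an irreducible representation of a subgroup $I\le H$. If $D_\sigma=1$, put $\varphi_\sigma=1_I$. Otherwise the elements that act as scalars form a proper subgroup $I_0<I$, and $|\chi_\sigma|/D_\sigma\le\beta$ on $I\setminus I_0$ for some $\beta\in[0,1)$. In that case put $\varphi_\sigma=\beta1_I+(1-\beta)1_{I_0}$. Each $\varphi_\sigma$ is positive definite on $H$, equals $1$ at the identity, and dominates $|\chi_\sigma|/D_\sigma$ on $I$. There are finitely many pairs $(I,\sigma)$, so for small $\kappa$ the mean of $\varphi_\sigma$ over $H$ is always at most $([H:I]D_\sigma)^{-\kappa}$.

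Now use induction on $k$, the case $k=0$ being trivial. With the notation of Section \ref{s:reps}, put $a_i=D_{\rho_i}^{-\kappa}$ and
$$\Psi(g)=\varphi_\sigma(h)\prod_{i=1}^d\Big(a_i+1_{\{ih=i\}}\big(\psi_{\rho_i}(g|_i)-a_i\big)\Big).$$
The function $\psi_{\rho_i}-a_i$ is positive definite and has mean zero. The map $g\mapsto g|_i$ is a homomorphism on the stabilizer of $i$. Extension by zero from a subgroup, sums and products all preserve positive definiteness. So $\Psi$ is positive definite, and $\Psi(1)=1$. By \eqref{e:theta} we have $\Psi\ge|\theta|$. Integrating first over the sections and using \eqref{e:dim}, we see that the mean of $\Psi$ is at most $D_\pi^{-\kappa}$.

The average of the conjugates of $\Psi$ is therefore a convex combination of normalized irreducible characters that dominates $|\chi_\pi|/D_\pi$. It is bounded by $1$, so mixing it with the constant function $1$ only increases it. In this way we make its mean exactly $D_\pi^{-\kappa}$.
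\end{proof}

Let $\rho$ be one of the $\rho_i$ of largest dimension. Keep only its factor in \eqref{e:theta} and average over conjugates. Since $H$ is transitive, we obtain
\begin{equation}\label{e:child}
\frac{|\chi_\pi(g)|}{D_\pi}\le D_\rho^{-1/2}+\frac1d\sum_{i:\,ig=i}\psi_\rho(g|_i).
\end{equation}

\subsection{Traces and common fixed vertices}\label{s:fixed}
Consider a finite alphabet. Some letters are \emph{random} and stand for independent Haar-random elements of $W^n$. The others are \emph{constant} and stand for fixed elements. The Schreier graph on $X_m$ has an edge from $x$ to $xa$ for each vertex $x$ and letter $a$, and the edge is called random or constant according to $a$. A word and a starting vertex determine a path, the \emph{trace}. If two words fix $x$, let $\Theta(x)$ be the union of their traces from $x$.

Fix $m_1$. Call a pair of words \emph{nondegenerate} if the following holds for all values of the random letters: whenever both words fix a vertex $x$ of level at least $m_1$, one can delete two random edges from $\Theta(x)$ without disconnecting it. The proof below follows a trace down a ray, much as in \cite{AV,GHSSV}.

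\begin{lem}
There is $\alpha>0$ such that almost surely, for all large $m$, no nondegenerate pair of words of length at most $\alpha m$ has a common fixed vertex in $X_m$.
\end{lem}

\begin{proof}
Fix such a pair and a vertex $x_m\in X_m$, with ancestors $x_j\in X_j$. Put $L=\lfloor2\alpha m\rfloor$. Let $E_j$ be the event that both words fix $x_{j+1}$ and the natural surjection $\Theta(x_{j+1})\to\Theta(x_j)$ is bijective on vertices. It is determined by the action on $X_{j+1}$. The graphs $\Theta(x_j)$ have at most $L+1$ vertices. So if both words fix $x_m$, then $E_j$ holds for all but at most $L$ values of $j<m$.

Let $j\ge m_1$ and condition on the action on $X_j$. We claim that $E_j$ has probability at most $d^{-2}$. We may assume that both words fix $x_j$. Choose two random edges whose deletion leaves $\Theta(x_j)$ connected, and condition also on the local permutations along all the other edges. Starting from $x_{j+1}$, these single out a child of each vertex of $\Theta(x_j)$, and on $E_j$ these children are the vertices of $\Theta(x_{j+1})$. So each of the two remaining local permutations must send a prescribed point to a prescribed point. They are independent and uniform in the transitive group $H$, which proves the claim.

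Thus, for large $m$, both words fix $x_m$ with probability at most $\binom mLd^{-2(m-m_1-L)}$. There are $nd^m$ vertices and $e^{O(\alpha m)}$ pairs of words. For small $\alpha$ the total is $O(d^{-m/2})$, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Labelled graphs}\label{s:graphs}
Graphs are finite and may have loops and multiple edges. An oriented edge $e$ has origin $oe$, terminus $te$ and reverse $\bar e\ne e$. We write $e\to e'$ if $oe'=te$ and $e'\ne\bar e$. A \emph{labelling} by a profinite group $K$ assigns elements $g_e\in K$ with $g_{\bar e}=g_e^{-1}$. In a \emph{random labelling} the geometric edges receive independent Haar-random labels. The label $g_\gamma$ of a walk $\gamma$ is the product of the labels along it.

A representation $\pi$ of $K$ on $V$ gives a self-adjoint operator on $V$-valued functions on the vertices:
$$(A_\pi f)(x)=\sum_{oe=x}\pi(g_e)f(te).$$
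If $\mathcal C_t(Y)$ is the set of closed walks of length $t$ in the graph $Y$, then
\begin{equation}\label{e:trace}
\tr A_\pi^t=\sum_{\gamma\in\mathcal C_t(Y)}\chi_\pi(g_\gamma).
\end{equation}

\section{Proof of the main theorem}

Fix almost free elements $u,u'\in W^n$. Let $c$ be Haar-random, and put $v=c^{-1}u'c$ and $\Gamma=\langle u,v\rangle$. Sections \ref{s:tame}--\ref{s:independent} are valid for every transitive $H$.

\subsection{Reduction to pairs of vertices}\label{s:pairs}
For distinct $x,y\in X_m$, the stabilizer $\Gamma_{x,y}$ of both vertices maps to $W^2$ by $\gamma\mapsto(\gamma|_x,\gamma|_y)$. Call $(x,y)$ \emph{good} if $\Gamma_{x,y}$ is expanding in $W^2$. Moving the pair by an element of $\Gamma$ conjugates the image, so goodness depends only on the $\Gamma$-orbit.

Suppose that all pairs on some level $m\ge1$ are good. The pointwise stabilizer $\Gamma(m)$ of $X_m$ has finite index in each $\Gamma_{x,y}$. By Lemma \ref{s:products} it is expanding in $W^{X_m}$, which is open in $W^n$. By Lemma \ref{s:expanding}, $\Gamma$ is expanding. Hence \emph{it is enough to show that, with probability tending to $1$ as $m\to\infty$, every orbit of pairs in $X_m$ contains a good pair.}

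\subsection{Few short words fix a vertex}\label{s:tame}
Here $u$ and $v$ also denote the generators of an abstract free group. Call an element of this group \emph{tame} if all exponents in its reduced form $u^{i_1}v^{j_1}u^{i_2}\cdots$ have absolute value at most $12$. The largest absolute exponent is subadditive under multiplication.

\begin{lem}
There is $\alpha\in(0,1/3]$ such that almost surely, for all large $m$,
\begin{equation}\label{e:few}
\text{each $x\in X_m$ is fixed by at most $m$ tame words of length $\le\alpha m$.}
\end{equation}
\end{lem}

\begin{proof}
Substitute $v^j=c^{-1}u'^jc$, with $c$ random and $u,u'$ constant. This at most triples lengths. Choose $m_1$ so that $u^j$ and $u'^j$ fix no vertex of level at least $m_1$ for $0<|j|\le48$. We claim that any two noncommuting tame words form a nondegenerate pair.

Suppose that they fix $x$, of level at least $m_1$. Their commutator is a nontrivial reduced word that involves $v$ and has exponents bounded by $48$. Its trace is a closed path in $\Theta(x)$. Between consecutive random edges this path follows some $u^j$ or $u'^j$ with $0<|j|\le48$, and so moves to a different vertex. Hence consecutive random edges are never reverses of each other. Now collapse each connected component of constant edges of $\Theta(x)$ to a point. The commutator becomes a nonempty nonbacktracking closed path, so the collapsed graph has a nonabelian fundamental group. It therefore has two edges outside a spanning tree, which proves the claim.

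By Lemma \ref{s:fixed}, for small $\alpha$ and large $m$, the tame words of length at most $\alpha m$ that fix a given $x\in X_m$ commute. So they lie in a cyclic group. A cyclic subgroup of a free group has at most $2L+1$ elements of length at most $L$.
\end{proof}

Until the end of Section \ref{s:independent} we take $m$ large, condition on the action of $c$ on $X_m$, and assume \eqref{e:few}. How large $m$ must be depends only on $\alpha$, $d$ and $n$.

\subsection{Positive words}\label{s:positive}
A \emph{positive word of $j$ steps} is a product of $j$ factors, each equal to $vu$ or $vu^2$. There are $2^j$ of them. They are distinct reduced words of length at most $3j$. Put $b=\lfloor\alpha m/30\rfloor$.

\begin{lem}
Let $x,y\in X_m$, possibly equal.
\begin{enumerate}
\item At most $m$ positive words $w$ of $b$ steps satisfy $xw=y$.
\item Let $\tau\ne1$ be a reduced word of length at most $3b$ with exponents bounded by $2$. At most $m^2$ positive words $w$ of $2b$ steps satisfy $xw\tau=yw$.
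\end{enumerate}
\end{lem}

\begin{proof}
In each case fix one solution $w_0$. In (1), the words $ww_0^{-1}$ are tame, have length at most $6b$ and fix $x$. So \eqref{e:few} applies.

In (2), the words $(w\tau w^{-1})(w_0\tau w_0^{-1})^{-1}$ are tame, have length at most $30b$ and fix $x$. So $w\tau w^{-1}$ takes at most $m$ values. If $w$ and $w'$ give the same value, then $w^{-1}w'$ has length at most $12b$ and lies in the cyclic centralizer of $\tau$. Each value therefore arises at most $24b+1\le m$ times.
\end{proof}

\subsection{Most traces are simple}\label{s:simple}
Fix an integer $M\ge2$, independent of $m$, such that $2^{Mb-1}\ge2^m|X_m|^2$ for large $m$. Let $w$ be a positive word of $Mb$ steps, and let $(x_j,y_j)$ be the image of a pair $(x,y)$ under its first $j$ steps. The vertices
$$x_j,\quad x_jv,\quad y_j,\quad y_jv\qquad(0\le j<Mb)$$
are \emph{marked} by $w$. Say that $w$ is \emph{simple at $(x,y)$} if these $4Mb$ vertices are distinct.

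\begin{lem}
Every $\Gamma$-orbit $Z$ of pairs of distinct vertices of $X_m$ contains pairs $(x,y)$ and $(x',y')$ such that at least $2^m$ positive words of $Mb$ steps are simple at $(x,y)$ and take it to $(x',y')$.
\end{lem}

\begin{proof}
Choose $(x,y)\in Z$ and $w$ independently and uniformly. Each $(x_i,y_i)$ is then uniform in $Z$. A coincidence between marked vertices has the form
$$z_iv^\delta=z'_jv^{\delta'},$$
where $z,z'$ stand for the symbols $x$ or $y$, $i\le j$, $\delta,\delta'\in\{0,1\}$, and $(z,i,\delta)\ne(z',j,\delta')$.

Suppose $j-i\ge b$. Given the starting pair and the first $j-b$ steps, the coincidence prescribes the value of $z'_j$. By Lemma \ref{s:positive}(1) it has probability at most $m2^{-b}$.

Suppose $j-i<b$. Then $z'_i\tau=z_i$, where $\tau=w'v^{\delta'-\delta}$ and $w'$ is a positive word of $j-i$ steps. If $\tau=1$ this says that $x_i=y_i$, which is false. There are at most $2^b$ other possibilities for $\tau$. For a fixed one, the probability that $z'_i\tau=z_i$ depends only on the law of $(x_i,y_i)$, so it is the same as for $i=2b$. By Lemma \ref{s:positive}(2) it is at most $m^22^{-2b}$.

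Thus each of the $O(m^2)$ coincidences has probability at most $m^22^{-b}$. So for some $(x,y)$, at least half of the words are simple. Among them take those with the most frequent endpoint $(x',y')$.
\end{proof}

\subsection{Independent sections}\label{s:independent}

\begin{prop}
Every $\Gamma$-orbit of pairs of distinct vertices of $X_m$ contains a pair $(x,y)$, fixed by words $\gamma_1,\dots,\gamma_{m^2}$ in $u$ and $v$, such that the elements $(\gamma_i|_x,\gamma_i|_y)$ of $W^2$ are independent and Haar-random. The pair and the words depend only on the action of $c$ on $X_m$.
\end{prop}

\begin{proof}
Take the pairs and the $2^m$ words given by Lemma \ref{s:simple}. Among these words we select $w_0,w_1,\dots,w_{m^2}$ in turn, so that for each $i\ge1$ some vertex $x_j$ and some vertex $y_{j'}$ of $w_i$ are not marked by an earlier word. To see that this is possible, let $F$ be the set of vertices marked so far, so $|F|=O(m^3)$. By Lemma \ref{s:positive}(1), at most $|F|^{M-1}m^M$ of our words have $x_b,x_{2b},\dots,x_{(M-1)b}$ all in $F$. The same holds with $y$ in place of $x$. These bounds are polynomial in $m$, so some word avoids both conditions.

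The variables $\xi_z=c|_{zc^{-1}}$, $z\in X_m$, are independent and Haar-random, and
$$v|_z=\xi_z^{-1}\cdot u'|_{zc^{-1}}\cdot\xi_{zv}.$$
So $w_i|_x$ and $w_i|_y$ are products of constants and of the $\xi_z^{\pm1}$ with $z$ marked by $w_i$. By simplicity each such variable occurs exactly once in the two products together. Condition on all variables other than $\xi_{x_j}$ and $\xi_{y_{j'}}$. This fixes the sections of the earlier words at $x$ and $y$. By invariance of Haar measure, $(w_i|_x,w_i|_y)$ is still Haar-random in $W^2$.

Hence the pairs $(w_i|_x,w_i|_y)$, $i\ge1$, are Haar-random, and are jointly independent of each other and of $(w_0|_x,w_0|_y)$. The word $\gamma_i=w_iw_0^{-1}$ fixes $x$ and $y$, and its sections there are $w_i|_x(w_0|_x)^{-1}$ and $w_i|_y(w_0|_y)^{-1}$.
\end{proof}

\subsection{Reduction to many generators}\label{s:many}

\begin{prop}
If $H$ is perfect, there is $N$ such that $N$ independent Haar-random elements of $W^2$ generate an expanding subgroup with probability at least $1/2$.
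\end{prop}

Assume this. Split the $m^2$ elements of Proposition \ref{s:independent} into blocks of size $N$. Under our conditioning, a given orbit then fails to contain a good pair with probability at most $2^{-\lfloor m^2/N\rfloor}$. There are at most $n^2d^{2m}$ orbits, and \eqref{e:few} holds with probability tending to $1$. By Section \ref{s:pairs}, \emph{the main theorem follows from Proposition \ref{s:many}.} The rest of this section proves that proposition.

\subsection{Random labels on a sparse graph}\label{s:lifting}
Fix an integer $q\ge3$, positive numbers $\alpha,\nu,s$, and $\lambda_0\in(2\sqrt q,q+1)$. Write $\lambda_0=z_0+q/z_0$ with $z_0>\sqrt q$. Through Section \ref{s:cavity}, constants and asymptotic notation depend only on these parameters and on $d$.

Call a graph \emph{$m$-sparse} if it has at most $d^m$ vertices, its degrees are at most $q+1$, and every ball of radius $\alpha m$ spans at most one cycle.

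\begin{prop}
There is $C_0$ such that the following holds for large $m$. Let $K$ be a profinite group whose irreducible representations satisfy $\sum_\pi D_\pi^{-s}\le s$. Let $Y$ be an $m$-sparse graph with a random labelling by $K$. With probability at least $1-e^{-m}$, all nontrivial irreducible representations $\pi$ of $K$ have both of the following properties.
\begin{enumerate}
\item If $\log D_\pi\le m^5$, then $\|A_\pi\|\le\lambda_0+C_0m^{-2}$.
\item If $\log D_\pi>m^5$, then $\|A_\pi\|\le\lambda+C_0m^{-2}$ for every $\lambda\in[\lambda_0,q+1]$ such that, for all even $t$,
\begin{equation}\label{e:hyp}
\sum_{\gamma\in\mathcal C_t(Y)}\frac{|\chi_\pi(g_\gamma)|}{D_\pi}\le d^m\big(\lambda^t+D_\pi^{-\nu}(q+1)^t\big).
\end{equation}
\end{enumerate}
\end{prop}

Note that $\lambda$ is allowed to depend on the labels. The proof takes the next four subsections.

\subsection{Removing the short cycles}\label{s:cycles}
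Put $R=\lfloor\alpha m/4\rfloor$. Let $Z$ be the set of vertices that lie on a cycle of length at most $R$. Deleting $Z$ leaves a graph $Y^\circ$ of girth greater than $R$. Denote its operators by $A_\pi^\circ$.

\begin{lem}
For every labelling, $\|A_\pi\|\le\max(2\sqrt q,\|A_\pi^\circ\|)+O(m^{-2})$.
\end{lem}

\begin{proof}
Let $\phi(x)$ be the angle $\min(1,\dist(x,Z)/R)\arcsin 1$. Given $f$, put $f_0=f\sin\phi$ and $f_1=f\cos\phi$, so that $\|f_0\|^2+\|f_1\|^2=\|f\|^2$. We have
\begin{multline*}
\langle A_\pi f,f\rangle-\langle A_\pi f_0,f_0\rangle-\langle A_\pi f_1,f_1\rangle\\
=\sum_e\big(1-\cos(\phi(oe)-\phi(te))\big)\langle\pi(g_e)f(te),f(oe)\rangle=O(R^{-2})\|f\|^2 .
\end{multline*}
The function $f_0$ is supported on $Y^\circ$. By sparseness, distinct short cycles are more than $2R$ apart. So each component of the graph spanned by the support of $f_1$ lies within distance $R$ of one short cycle, and contains at most one cycle. Orient this graph with all outdegrees at most $1$. On an edge oriented from $x$ to $y$ use
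$$2|f_1(x)||f_1(y)|\le q^{1/2}|f_1(x)|^2+q^{-1/2}|f_1(y)|^2 .$$
Summing gives $|\langle A_\pi f_1,f_1\rangle|\le2\sqrt q\,\|f_1\|^2$.
\end{proof}

\emph{It therefore suffices to bound $\|A_\pi^\circ\|$.} Fix $\pi\ne1$, acting on $V$, and abbreviate $A=A^\circ_\pi$, $D=D_\pi$ and $U_e=\pi(g_e)$.

\subsection{Representations of small dimension}\label{s:small}

\begin{lem}
For large $m$, $\Prob(\|A\|>\lambda_0)\le De^{-m^6}$.
\end{lem}

\begin{proof}
Define the nonbacktracking operator on $V$-valued functions on the oriented edges of $Y^\circ$ by $(B\Phi)(e)=U_e\sum_{e\to e'}\Phi(e')$. We first recall the Ihara--Bass argument. Suppose that $A$ has an eigenvalue greater than $\lambda_0$. The operator $z^2-zA+\deg-1$ has a negative eigenvalue at $z=z_0$ and is positive for large $z$. So it kills some $f\ne0$ for some $z>z_0$. Put $\Phi(e)=U_ef(te)-f(oe)/z$. Then $\sum_{oe=x}\Phi(e)=(z-1/z)f(x)$, whence $\Phi\ne0$ and $B\Phi=z\Phi$. Negative eigenvalues are treated by changing the sign of every $U_e$. Thus $\|A\|>\lambda_0$ implies $\|B^t\|_{\HS}\ge z_0^t$ for all $t$.

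Take $t=m^7$. The expectation $\E\|B^t\|^2_{\HS}$ is the sum of
$$\E\,\chi_\pi\big(g_{e_0}\cdots g_{e_{t-1}}(g_{e'_0}\cdots g_{e'_{t-1}})^{-1}\big)$$
over pairs of nonbacktracking paths $e_0,\dots,e_t$ and $e'_0,\dots,e'_t$ with $e_0=e'_0$ and $e_t=e'_t$. Each term has absolute value at most $D$. Since $\E\,U_e=0$, a term vanishes if some geometric edge occurs exactly once in it. For the other terms the union $\Theta$ of the two paths is connected, and has at most $t+1$ edges and at most two vertices of degree one.

We count such subgraphs. Put $k=\lfloor R/2\rfloor$. By the Moore bound of Alon, Hoory and Linial \cite{AHL}, a graph of girth greater than $2k$ and average degree $a\ge2$ has at least $(a-1)^k$ vertices. Since $\log t=o(k)$, the average degree of $\Theta$ is at most $2+o(1)$. Hence a spanning tree of $\Theta$ omits $o(t)$ edges, and consequently has $o(t)$ leaves. Traverse this tree depth first from a leaf. The traversal changes direction $o(t)$ times, so there are $e^{o(t)}$ patterns of moves towards and away from the root. There are at most $d^m$ roots, and at most $(q+1)q^t$ choices for the moves away from the root. The omitted edges are $o(t)$ of the $O(t)$ edges that meet the tree. In all there are at most $q^te^{o(t)}$ possibilities for $\Theta$.

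A nonbacktracking path of length at most $k$ is determined by its ends. So $\Theta$ contains at most $(t+2)^{(t+1)/k+2}=e^{o(t)}$ nonbacktracking paths with $t+1$ edges. Thus $\E\|B^t\|^2_{\HS}\le Dq^te^{o(t)}$. Since $z_0^2>q$, Markov's inequality gives the lemma.
\end{proof}

The sum of $D_\pi$ over the representations with $\log D_\pi\le m^5$ is at most $se^{(s+1)m^5}$. So part (1) of Proposition \ref{s:lifting} fails with probability at most $e^{-m}/2$.

\subsection{Large dimension: nearly orthogonal subspaces}\label{s:large}
Now let $\log D>m^5$, and put
$$\eta=m^{-2},\qquad\delta=D^{-1/m^3}<e^{-m^2},\qquad\ell=\lfloor\sqrt m\rfloor,\qquad L=\lfloor R/3\rfloor .$$
Fix a vertex $x$ of $Y^\circ$, and let $\Sigma_j$ be the sphere of radius $j$ about it in $Y^\circ$. For large $m$ the ball of radius $\ell+L+1$ spans a tree. Delete from $Y^\circ$ the vertices at distance less than $\ell$ from $x$. Call the remaining graph $Y^x$ and its operator $A^x$.

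Let $Q$ be the span of $\lfloor\delta D\rfloor$ orthonormal eigenvectors of $A^x$ whose eigenvalues are largest in absolute value, or the whole space if its dimension is smaller. We choose $Q$ by a fixed rule that depends only on $A^x$. For $y\in\Sigma_\ell$ put $V_y=\{f(y):f\in Q\}\le V$. Let $\gamma_y$ be the geodesic from $x$ to $y$, and let $P_y$ be the orthogonal projection onto $\pi(g_{\gamma_y})V_y$.

\begin{lem}
For large $m$ the following hold.
\begin{enumerate}
\item With probability at least $1-D^{1-m/2}$,
\begin{equation}\label{e:orth}
\Big\|\sum_{y\in\Sigma_\ell}P_y\Big\|\le m^4 .
\end{equation}
\item If $\lambda\in[\lambda_0,q+1]$ satisfies \eqref{e:hyp}, then $A^x$ has norm at most $\lambda+\eta$ on $Q^\perp$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Condition on the labels of $Y^x$, which determine the spaces $V_y$. The paths $\gamma_y$ use no edge of $Y^x$, and the last edge of each lies on none of the others. So the $g_{\gamma_y}$ are independent and Haar-random. By Schur's lemma, $\E P_y$ is the scalar $\dim V_y/D\le\delta$.

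We use the matrix Chernoff inequality \cite[Theorem 1.1]{Tr} in the following form. If $P_y$ are independent $D\times D$ matrices with $0\le P_y\le1$ and $\|\sum\E P_y\|\le\mu$, then $\Prob(\|\sum P_y\|\ge a)\le D(e\mu/a)^a$ for $a\ge\mu$. Take $\mu=(q+1)^\ell\delta$ and $a=m^4$. For large $m$ we have $e\mu\le\delta^{1/2}$, so the probability is at most $D\delta^{m^4/2}=D^{1-m/2}$.

(2) Let $t$ be the largest even integer with $(q+1)^t\le D^\nu$. Closed walks in $Y^x$ are closed walks in $Y$. So \eqref{e:trace} and \eqref{e:hyp} give $\tr(A^x)^t\le2d^mD\lambda^t$. The number of eigenvalues of absolute value greater than $\lambda+\eta$ is therefore at most
$$2d^mD\Big(1+\frac\eta{q+1}\Big)^{-t}\le2d^mD^{1-c_1/m^2}$$
for a constant $c_1>0$. Since $\log D>m^5$, this is at most $\delta D$ for large $m$.
\end{proof}

The event \eqref{e:orth} does not involve $\lambda$. Sum its failure probability over all $x$ and all $\pi$ with $\log D_\pi>m^5$. The total is at most $d^ms\exp\big(m^5(s+1-m/2)\big)\le e^{-m}/2$. \emph{Proposition \ref{s:lifting} now follows from the deterministic lemma below.}

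\subsection{Large dimension: excluding an eigenvector}\label{s:cavity}

\begin{lem}
Let $m$ be large. If \eqref{e:orth} holds for every $x$, and $\lambda\in[\lambda_0,q+1]$ satisfies \eqref{e:hyp}, then $\|A\|\le\lambda+2\eta$.
\end{lem}

\begin{proof}
Suppose that $Af=\theta f$ with $f\ne0$ and $|\theta|>\lambda+2\eta$. Changing the sign of every $U_e$ negates $A$ and $A^x$, and allows us to keep $Q$, $V_y$ and $P_y$. The argument below is unaffected by this change, so we may assume $\theta>0$.

\emph{Step 1: expanding $f(x)$ over a sphere.} There are numbers $\zeta_e\in(0,1/z_0]$, indexed by the oriented edges of $Y^\circ$, with
\begin{equation}\label{e:zeta}
\zeta_e=\Big(\theta-\sum_{e\to e'}\zeta_{e'}\Big)^{-1}.
\end{equation}
Indeed, the right side is monotone in $\zeta$ and preserves the bound $1/z_0$, because $\theta-q/z_0\ge z_0$. So iteration from $0$ converges to a solution. These are the Green functions of the branches of the universal cover. As in \cite{AS}, put
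$$\Phi(e)=U_ef(te)-\zeta_ef(oe).$$
The eigenvalue equation and \eqref{e:zeta} give
$$\Phi(e)=\zeta_eU_e\sum_{e\to e'}\Phi(e'),\qquad\sum_{oe=x}\Phi(e)=\Big(\theta-\sum_{oe=x}\zeta_e\Big)f(x).$$
The last coefficient is at least $z_0-1/z_0\ge1$.

Fix $x$. For $y\ne x$ in the ball of radius $\ell+L+1$, let $e_y$ be the last edge of the geodesic from $x$ to $y$, and let $y^-$ be its origin. Write $\zeta_y=\zeta_{e_y}$ and $U_y=U_{e_y}$. Applying the first identity $\ell-1$ times in the second, we find scalars $0\le c_y\le z_0^{1-\ell}$ with
\begin{equation}\label{e:sphere}
|f(x)|\le\Big|\sum_{y\in\Sigma_\ell}c_y\,\pi(g_{\gamma_y})\big(f(y)-\zeta_yU_y^{-1}f(y^-)\big)\Big| .
\end{equation}

\emph{Step 2: the vectors in parentheses nearly lie in the spaces $V_y$.} Let $f'$ be the restriction of $f$ to $Y^x$. Then $(\theta-A^x)f'=\omega$, where $\omega(y)=U_y^{-1}f(y^-)$ on $\Sigma_\ell$ and $\omega=0$ elsewhere. Define $h$ on $Y^x$ by
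$$h(y)=\begin{cases}\zeta_y\,\omega(y)&y\in\Sigma_\ell,\\ \zeta_yU_y^{-1}h(y^-)&y\in\Sigma_j,\quad\ell<j\le\ell+L,\\ 0&\text{otherwise.}\end{cases}$$
By \eqref{e:zeta}, the equation $(\theta-A^x)h=\omega$ holds outside $\Sigma_{\ell+L}\cup\Sigma_{\ell+L+1}$. On those two spheres the error has norm at most a constant times the norm of $h$ on $\Sigma_{\ell+L}$. From each sphere to the next, the squared norm of $h$ is multiplied by at most $q/z_0^2<1$. As $L$ is linear in $m$, for large $m$ we get
$$\|(\theta-A^x)(f'-h)\|\le C(\sqrt q/z_0)^L\|\omega\|\le\eta q^{-\ell}\|\omega\| .$$
The space $Q$ is invariant under $A^x$, and $\theta-A^x\ge\eta$ on $Q^\perp$ by Lemma \ref{s:large}(2). So $f'-h$ is within $q^{-\ell}\|\omega\|$ of $Q$. Evaluating on $\Sigma_\ell$, we can write
$$f(y)-\zeta_yU_y^{-1}f(y^-)=a_y+r_y,\qquad a_y\in V_y,\qquad\sum_y|r_y|^2\le q^{-2\ell}\|\omega\|^2 .$$

\emph{Step 3: square root cancellation.} Put
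$$E_x=\sum_{y\in\Sigma_\ell}\big(|f(y)|^2+|f(y^-)|^2\big).$$
Both $\|\omega\|^2$ and $\sum|a_y|^2$ are $O(E_x)$. Vectors $w_y$ in the ranges of the $P_y$ satisfy $|\sum w_y|^2\le\|\sum P_y\|\sum|w_y|^2$. In \eqref{e:sphere}, use this and \eqref{e:orth} for the $a_y$. For the $r_y$ use the Cauchy--Schwarz inequality and $|\Sigma_\ell|\le(q+1)q^{\ell-1}$. The result is
$$|f(x)|^2\le Cm^4z_0^{-2\ell}E_x .$$
At most $(q+1)q^{\ell-1}$ nonbacktracking paths of length $\ell$ have a given last vertex, and the same is true for the last vertex but one. So summing over $x$ gives
$$\|f\|^2\le C'm^4(q/z_0^2)^\ell\,\|f\|^2 .$$
Since $\ell=\lfloor\sqrt m\rfloor$, this is false for large $m$.
\end{proof}

\subsection{Induction towards the root}\label{s:induction}
Let $a_1,\dots,a_r$ be independent Haar-random elements of $W$, where $r\ge2$, and put $q=2r-1$. Let $Y_m$ be their Schreier graph on level $m$ of $T$, and give the edge from $x$ to $xa_i$ the label $a_i|_x$. Given the action on level $m$, this is a random labelling by $W$. Write $A_{m,\pi}$ for its operators.

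\begin{thm}
If $H$ is perfect then almost surely
$$\limsup_{m\to\infty}\ \sup_{\pi\ne1}\|A_{m,\pi}\|\le2\sqrt q,$$
where $\pi$ runs over all nontrivial irreducible representations of $W$.
\end{thm}

\begin{proof}
All letters are now random. If two noncommuting words fix $x$, then $\Theta(x)$ has a nonabelian fundamental group. So every noncommuting pair is nondegenerate. If the ball of radius $j$ about $x$ spans two cycles, then two noncommuting words of length at most $2j+1$ fix $x$. By Lemma \ref{s:fixed} there is thus an $\alpha>0$ for which, almost surely, $Y_m$ is $m$-sparse for all large $m$.

Fix $\lambda_0\in(2\sqrt q,q+1)$. Take $s$ from Lemma \ref{s:reps}, and put $\nu=\kappa/(2d)$ with $\kappa$ from Lemma \ref{s:majorant}. By the Borel--Cantelli lemma there is almost surely an $m_0$ such that the conclusions of Proposition \ref{s:lifting} hold for every $Y_m$ with $m\ge m_0$. This does not require independence between the levels.

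Let $\Lambda(m,k)$ be the maximum of $\lambda_0$ and of the norms $\|A_{m,\pi}\|$ over the nontrivial irreducible representations of $W_k$. Thus $\Lambda(m,0)=\lambda_0$ and $\Lambda(m,k)\le q+1$. For an irreducible representation $\rho$ of $W_k$, expanding $\psi_\rho$ in characters and using \eqref{e:trace} gives
\begin{equation}\label{e:psi}
\sum_{\gamma\in\mathcal C_t(Y_m)}\psi_\rho(g_\gamma)\le d^m\big(\Lambda(m,k)^t+D_\rho^{-\kappa}(q+1)^t\big).
\end{equation}
We claim that, after increasing $m_0$, for all $m\ge m_0$ and all $k$,
\begin{equation}\label{e:rec}
\Lambda(m,k+1)\le\Lambda(m+1,k)+C_0m^{-2}.
\end{equation}

Let $\pi\ne1$ be an irreducible representation of $W_{k+1}$. If $\log D_\pi\le m^5$, the required bound is Proposition \ref{s:lifting}(1). Otherwise let $\rho$ be the representation of $W_k$ in \eqref{e:child}. Closed walks in $Y_{m+1}$ correspond bijectively to pairs consisting of a closed walk $\gamma$ in $Y_m$ and a point $i\in\{1,\dots,d\}$ fixed by $g_\gamma$. The label of the walk in $Y_{m+1}$ is $g_\gamma|_i$. So \eqref{e:child}, together with \eqref{e:psi} at level $m+1$, gives
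\begin{align*}
\sum_{\gamma\in\mathcal C_t(Y_m)}\frac{|\chi_\pi(g_\gamma)|}{D_\pi}
&\le d^m(q+1)^tD_\rho^{-1/2}+\frac1d\sum_{\gamma\in\mathcal C_t(Y_{m+1})}\psi_\rho(g_\gamma)\\
&\le d^m\big(\Lambda(m+1,k)^t+2D_\rho^{-\kappa}(q+1)^t\big).
\end{align*}
By \eqref{e:dim} and $\log D_\pi>m^5$, we have $2D_\rho^{-\kappa}\le D_\pi^{-\nu}$ once $m$ is large in terms of $H$. So \eqref{e:hyp} holds with $\lambda=\Lambda(m+1,k)$, and Proposition \ref{s:lifting}(2) proves the claim.

Iterating \eqref{e:rec} gives $\Lambda(m,k)\le\lambda_0+C_0\sum_{j\ge m}j^{-2}$ for $m\ge m_0$, uniformly in $k$. Let $m\to\infty$, and then let $\lambda_0$ decrease to $2\sqrt q$ along a sequence.
\end{proof}

\subsection{Two coordinates}\label{s:two}
We can now prove Proposition \ref{s:many}. Keep the notation and parameters of Section \ref{s:induction}, with $r=2$ and $\lambda_0$ fixed. Given $Y_m$, take a second random labelling $(g'_e)$, independent of the first. Then $(g_e,g'_e)$ is a random labelling by $W^2$, and the representations of $W^2$ satisfy $\sum D_\pi^{-s}\le9/4\le s$. With probability tending to $1$, both of the following hold:
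\begin{itemize}
\item for each of the two labellings by $W$, all nontrivial irreducible representations have operators of norm at most $\lambda_0$;
\item the conclusions of Proposition \ref{s:lifting} hold for the labelling by $W^2$.
\end{itemize}
For the first item we use Theorem \ref{s:induction} and the fact that the two labelled graphs have the same law.

Let $\pi=\rho\otimes\rho'$ be a nontrivial irreducible representation of $W^2$, with, say, $D_\rho\ge D_\pi^{1/2}$. Then $|\chi_\pi(g,g')|/D_\pi\le\psi_\rho(g)$. So \eqref{e:psi} gives \eqref{e:hyp} with $\lambda=\lambda_0$. Hence $\|A_\pi\|\le\lambda_0+C_0m^{-2}$ for all $\pi\ne1$.

Fix $m$ so large that this event has probability at least $1/2$ and that $\lambda_0+C_0m^{-2}<(q+1)(1-\eps)$ for some $\eps>0$. Let $S$ be the list of the $N=2d^m$ labels. They are independent Haar-random elements of $W^2$. If some $\pi\ne1$ had an $(S,\eps)$-invariant vector, then the constant function with that value would show that $\|A_\pi\|\ge(q+1)(1-\eps)$. So on our event, $\langle S\rangle$ is expanding by Lemma \ref{s:expanding}. This proves Proposition \ref{s:many}, and with it the main theorem. \qed

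\section{Proofs of the corollaries and the dimension theorem}

\subsection{Random generators}\label{s:cor1}
Let $a_1,a_2,c\in W$ be independent and Haar-random. Then $a_1$ and $a_2$ are almost free with probability one, and $(a_1,c^{-1}a_2c)$ has the same law as $(a_1,a_2)$. By the main theorem and Fubini's theorem, $\langle a_1,a_2\rangle$ is almost surely expanding. So is any group that contains it, by Lemma \ref{s:expanding}. Functions on the image of $\Gamma$ in $W_k$ pull back to $\overline\Gamma$, so the gap passes to all the Cayley graphs.

Now let $H=\Alt(d)$ with $d\ge5$, and let $p_k$ be the probability that two random elements generate $W_k$. Then $p_k$ decreases to the probability $p_\infty$ that two random elements generate a dense subgroup of $W$. Bhattacharjee \cite{Bh} proved that $p_\infty>0$. For small $\eps$, with probability at least $(1-\delta/2)p_\infty$, the pair generates every $W_k$ with gap at least $\eps$. This probability exceeds $(1-\delta)p_k$ for large $k$. Decreasing $\eps$ takes care of the finitely many other $k$. \qed

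\subsection{Regular trees}
Let $G=U(F)$, and let $H$ be a point stabilizer of $F$, acting on the other $d$ points. We use the following facts from \cite[Section 3.2]{BM} and \cite{CDM}. The group $G$ is unimodular. The pointwise stabilizer $K$ of an edge is $W(H)^2$, acting on the two half-trees. Since $F$ is $2$-transitive, every open subgroup of $G$ is compact or has index at most $2$.

Call an element \emph{elliptic} if it fixes a vertex or the midpoint of an edge. Almost every elliptic element is almost free. Indeed, a Haar-random element of the stabilizer of such a point permutes the finitely many rooted $d$-ary trees around it. Given this permutation, its first return to each of the trees is Haar-random in $W$, and Section \ref{s:sections} applies.

Fix an almost free elliptic $a$ and a coset $b_0K$. Since $\langle a\rangle$ has compact closure, there is $k\ge1$ such that $u=a^k$ and $u'=b_0^{-1}a^kb_0$ both lie in $K$. For $b=b_0c$ with $c\in K$, the group $\langle a,b\rangle\cap K$ contains $u$ and $c^{-1}u'c$. By the main theorem it is expanding in $K$ for almost every $c$. There are countably many cosets. Hence the set $\mathcal N$ of tuples $(a_1,\dots,a_r)$ for which $a_1$ is elliptic but $\Gamma\cap K$ is not expanding in $K$ is null.

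We finish as in \cite{AG2}. Nielsen transformations preserve Haar measure on $G^r$ and do not change $\Gamma$. So almost every tuple is Nielsen equivalent to no member of $\mathcal N$. By Weidmann's theorem \cite[Theorem 7]{We}, in the form stated in \cite{AG2}, a tuple of tree automorphisms either generates a free group acting freely, or is Nielsen equivalent to a tuple whose first entry is elliptic. In the first case $\Gamma$ is discrete. In the second, $\Gamma\cap K$ is expanding in $K$. Then $\overline\Gamma$ is open, and the gap on the compact open set $\overline\Gamma\cap K$ is a local spectral gap with respect to that set. If $\overline\Gamma$ is compact, Lemma \ref{s:expanding} gives a gap on all of it. \qed

\subsection{Large subgroups}\label{s:largegroups}
From now on $H=C_p$. Call a sequence of subgroups $P_k\le W_k^N$, with $N$ fixed, \emph{large} if $\log[W_k^N:P_k]=o(p^k)$. Call a subgroup of $W^N$ large if the sequence of its images is. Since $\log_p|W_k|=(p^k-1)/(p-1)$, a subgroup of $W$ is large exactly when its closure has dimension $1$. Largeness of sequences is preserved by finite intersections, by projections, and by passing to subgroups of bounded index. The next lemma is a version for sequences of a special case of \cite[Theorem 5]{AV}.

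\begin{lem}
If $P_k\le W_k$ is a large sequence, so is the sequence of derived subgroups $P_k'$.
\end{lem}

\begin{proof}
Fix $j$ and put $M=p^{k-j}$. The stabilizer of level $k-j$ in $W_k$ is $W_j^M$, and $B=P_k\cap W_j^M$ has index $e^{o(M)}$ in it. Let $B_i$ be the group of $i$th coordinates of the elements of $B$ whose earlier coordinates are trivial. Then $|B|=\prod|B_i|$, so $B_i=W_j$ for all but $o(M)$ values of $i$. The groups defined in the same way from $B'$ contain $B_i'$. Since $[W_j:W_j']=p^j$,
$$\log_p|P_k'|\ge(1-o(1))\,p^{k-j}\Big(\frac{p^j-1}{p-1}-j\Big)$$
as $k\to\infty$. As $j$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The dimension theorem}
By \cite[Theorem 7.2]{AV}, three independent Haar-random elements of $W$ almost surely generate a large subgroup. Condition on the event, of positive probability, that all three fix the first level. They are then independent and Haar-random in $W^p$. Projecting, we see that three independent Haar-random elements of $W^2$ almost surely generate a large subgroup.

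As in Section \ref{s:cor1}, we may take $\Gamma=\langle u,c^{-1}u'c\rangle$ with $u,u'\in W$ fixed and almost free. By Lemma \ref{s:tame} and Proposition \ref{s:independent}, almost surely there is $m\ge1$ such that every orbit of pairs of distinct vertices in $X_m$ contains a pair for which $\Gamma_{x,y}$ has large image in $W^2$. By conjugation this holds for all such pairs. So the level stabilizer $\Gamma(m)\le W^{X_m}$ has a large projection to any two coordinates.

Let $L_k$ be the image of $\Gamma(m)$ in $W_k^{X_m}$, and fix $x\in X_m$. For $y\ne x$, let $N_{k,y}\le W_k$ consist of the $x$-coordinates of the elements of $L_k$ with trivial $y$-coordinate. Its index is at most that of the projection of $L_k$ to the coordinates $x,y$. So the sequence $P_k=\bigcap_{y\ne x}N_{k,y}$ is large.

For each $y\ne x$ take an element of $L_k$ with trivial $y$-coordinate. The iterated commutator of these elements is trivial in every coordinate except $x$. Their $x$-coordinates can be arbitrary elements of $P_k$. Hence the intersection of $L_k$ with the factor $x$ contains the $(|X_m|-1)$st term of the lower central series of $P_k$, and therefore a fixed term of its derived series. By Lemma \ref{s:largegroups} these intersections form a large sequence.

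This holds for every $x$, so $\Gamma(m)$ is large in $W^{X_m}$. Hence $\Gamma$ is large in $W$. \qed

\end{document}
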